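# Random triangulated surfaces of prescribed genus: asymptotic enumeration and the length spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find an asymptotic equivalent for the number of triangulations with $2n$ faces and genus $g$, in every regime where $g\to\infty$. We then determine the limiting length spectrum of a uniform triangulation whenever $g\to\infty$ and $g/n$ stays away from $1/2$. It is an explicit Poisson process. When $g=o(n)$, lengths multiplied by $(240g/n)^{1/4}$ converge to the process that Mirzakhani and Petri found for Weil–Petersson random hyperbolic surfaces.

## 1. Introduction

Glue $2n$ oriented triangles at random along their sides, as in Brooks–Makover [BM]. Condition the surface to be connected and of genus $g$, and call the result $\mathbf M_{n,g}$. Equivalently, choose uniformly among the $\tau(n,g)$ rooted triangulations of genus $g$ with $2n$ faces, with loops and multiple edges allowed. The number of vertices is $V=n+2-2g$.

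Petri [P, §6] asked how the length spectrum behaves under an arbitrary restriction on the topology. He showed that its limit is unchanged when one conditions on a non-negligible set of genera, or on the maximal genus. Both cases concern surfaces with $V=O(\log n)$. We treat the genera far from this window, where the spectrum does depend on the genus.

### Results

For $n>2g>0$, let $\kappa>0$ be the unique solution of
$$1-\frac{2g}{n}=\frac{3\kappa\coth\kappa}{2+\cosh^2\kappa},\tag{1}$$
and put
$$u=\frac1{\sinh^2\kappa},\qquad x=\frac{u\sqrt{1+u}}{4(1+3u)^{3/2}},\qquad A=\frac{\sinh 2\kappa+4\tanh\kappa}{3}-2\kappa,\tag{2}$$
$$\sigma^2=n\Big(\frac n{2g}-1-\frac32u(1+u)\Big).$$

**Theorem 1.** *Let $g\to\infty$ and $n\ge 2g-1$.*

*(i) If $V/\log n\to\infty$, then*
$$\tau(n,g)\sim\frac{1+3u}{2\pi^2(1+u)^{1/4}}\cdot\frac{\Gamma(2g-\frac32)}{\sigma\,A^{2g-3/2}\,x^{n}}.$$

*(ii) If $V=O(\log n)$, then*
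$$\tau(n,g)\sim\frac{6^n(n-1)!}{\pi}\cdot\frac{(\log 6n)^{V-1}}{(V-1)!\,\Gamma(1+V/\log n)}.$$

The *length* of a free homotopy class is the least number of edges of a closed path in the class. The *length spectrum* is the multiset of lengths of the nontrivial primitive unoriented classes. Its minimum is the *systole*.

**Theorem 2.** *Let $g\to\infty$ and $g/n\to\theta\in[0,\frac12)$.*

*(i) If $\theta>0$, the numbers of classes of lengths $\ell=1,2,\dots$ in the length spectrum of $\mathbf M_{n,g}$ converge jointly to independent Poisson variables with means*
$$\frac{\cosh(2\kappa\ell)-1}{\ell},$$
*where $\kappa$ solves (1) with $g/n=\theta$.*

*(ii) If $\theta=0$, the length spectrum multiplied by $(240g/n)^{1/4}$ converges in distribution to the Poisson process on $[0,\infty)$ with intensity*
$$\frac{\cosh s-1}{s}\,ds.$$
*In particular,*
$$\mathbb P\big((240g/n)^{1/4}\,\mathrm{sys}(\mathbf M_{n,g})>r\big)\to\exp\Big(-\int_0^r\frac{\cosh s-1}{s}\,ds\Big).$$

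In (ii) the genus may tend to infinity arbitrarily slowly. The limit is exactly the Mirzakhani–Petri process [MP].

If the triangles are made equilateral with unit sides, the length of each class changes by a factor between $1/2$ and $1$. So the systole of the equilateral surface has order $(n/g)^{1/4}$ in probability throughout the range of Theorem 2. We make no claim about the uniformized hyperbolic metric.

### Previous work

*Enumeration.* Gao [G1] found the asymptotics of $\tau(n,g)$ for fixed $g$. For $g/n\to\theta$, Budzinski and Louf [BL] determined $\tau(n,g)$ up to a factor $e^{o(n)}$, together with the limit of $\tau(n-1,g)/\tau(n,g)$. Ratios in the genus direction are studied in [BCL, S].

Elvey Price, Fang, Louf and Wallner [EFLW] obtained full bivariate asymptotics for one-face maps, whose recurrence is linear. They left the case of triangulations with $0<\theta<1/2$ as their Conjecture 27. Theorem 1(i) supplies the asymptotic equivalent sought there, in our own parametrization and on a larger range.

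Part (ii) is a short complement, proved by Gamburd's method [Ga]. It was known up to a constant when $V/\log n$ stays in a compact subset of $(0,2)$ [G2]. An analogue of Theorem 1 for Weil–Petersson volumes was recently obtained in [W].

*Geometry.* For $g$ proportional to $n$, there are results on the local limit [BL], on distances [BCL, T] and on the separating systole [S]. Poisson laws like those of Theorem 2 were known for one-face maps [JL1, JL2], for metric ribbon graphs [BGL], and for tight geodesics on hyperbolic surfaces with many cusps [BuL]. To my knowledge, no limit law for the length spectrum or the systole of $\mathbf M_{n,g}$ was known in either regime of Theorem 2.

### Method

We transform the Goulden–Jackson recurrence into a recurrence between polynomials with positive coefficients. Coefficient by coefficient, and up to summable errors, raising the genus by one then amounts to differentiating twice with respect to $A$. This yields growth of the "instanton" form predicted for matrix models in [MSW]. Summable comparison errors also appear in [EFLW]. Normalization by Painlevé I and Fourier bounds from a positive factor also appear in [W].

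For Theorem 2 we follow the moment method of [MP] and the treatment of separating curves in [Mi]. As in [BuL], we cut along tight curves, here using the enumerative theory of Bouttier, Guitter and Miermont [BGM]. A class can have exponentially many shortest representatives, and Sections 6 and 7 deal with this multiplicity.

Throughout, $c,C$ are positive constants that may change from line to line, and $\preceq$ denotes coefficientwise inequality.

## 2. The parametrization

Use (2) to regard $u,\kappa,A$ as functions of $x\in(0,x_c)$, where $x_c=1/(12\sqrt3)$. Put
$$D=x\partial_x,\qquad R=\sqrt{\frac{1+3u}{1+u}},\qquad q=e^{-\kappa}.$$
Direct computation gives
$$D=u(1+u)(1+3u)\partial_u,\qquad DR=uR,\qquad 4xR=\frac{u}{1+3u},$$
$$xR^3=\frac{R^2-1}{8}=\frac1{(q+q^{-1})^2},\qquad u=\frac{4q^2}{(1-q^2)^2},$$
$$A=\frac2{3u}\int_1^\infty\frac{ds}{s^2(1+us)^{3/2}},\qquad -\frac{d}{dA}=\frac32u^2(1+u)^{3/2}\partial_u.\tag{3}$$

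Define
$$\mu=-D\log A=\frac{2(1+3u)}{3u\sqrt{1+u}\,A}.$$
By (3), $\mu$ increases from $1$ to $\infty$ with positive derivative. Moreover $D\mu=\mu(\mu-1-\frac32u(1+u))$. Equation (1) says $n=2g\mu$, and then $\sigma^2=2gD\mu$.

The behaviour at the two ends is as follows.

- As $u\to\infty$: $A\sim\frac4{15}u^{-5/2}$, $\ \mu\sim\frac{15}2u^2$ and $D\mu\asymp u^4$.
- As $u\to0$: $A\sim\frac2{3u}$ and $D\mu\sim\mu-1\sim\frac32u\log\frac1u$.

Differentiating the formula for $D\mu$ once more, we get for all $u>0$
$$D\log u+\mu+|D^2\mu|/D\mu\le C(1+u)^2.\tag{4}$$

For a power series $f$ in $x$, write $\varphi_f(s)=f(xe^{is})/f(x)$.

**Lemma 3.** *The series $u,R,q^2$ have nonnegative coefficients in $x$. For bounded $\kappa$, $|s|\le\pi$ and $y=|s|/\kappa^4$,*
$$|\varphi_u|\le(1+cy^2)^{-1/4},$$
$$|\varphi_{q^2}|\le e^{-c\kappa\min(y^2,\,y^{1/4})},\qquad|\varphi_{q^2}'|\le C\kappa^{-3}(1+y)^{-3/4},$$
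$$|\varphi_{R}|\le e^{-c\kappa^2\min(y^2,\,y^{1/2})},\qquad|\varphi_{R}'|\le C\kappa^{-2}(1+y)^{-1/2}.$$

*Proof.* The equations for $Du$ and $DR$ show that all nonconstant coefficients of $u$ and $R$ are positive. The same holds for $q^2$, because $1+q^2$ is the Catalan series evaluated at $(R^2-1)/8$.

On the closed disc $|z|\le x_c$ minus the point $x_c$, we have $|R|<\sqrt3$ and $|R^2-1|<2$. So the three functions are analytic there. This proves the bounds when $\kappa$ is bounded below.

Now let $\kappa\to0$. Since $1-x/x_c=\kappa^4/6+O(\kappa^6)$, there are convergent Puiseux expansions in $\zeta=1-z/x_c$ with leading terms
$$u\sim(6\zeta)^{-1/2},\qquad-\log q^2\sim2(6\zeta)^{1/4},\qquad\log(\sqrt3/R)\sim\tfrac13(6\zeta)^{1/2}.$$
For $z=xe^{is}$ we have $|\arg\zeta|\le\pi/2$ and $|\zeta|\asymp\kappa^4+|s|$. This gives the derivative bounds. It also gives the other bounds for $y\ge y_0$, where $y_0$ is a large constant.

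On $[0,y_0]$, the functions $-\log|\varphi_u|$, $-\kappa^{-1}\log|\varphi_{q^2}|$ and $-\kappa^{-2}\log|\varphi_R|$ vanish to second order at $0$. They converge in $C^2$ to positive multiples of
$$\log|1-6iy|,\qquad \Re(1-6iy)^{1/4}-1,\qquad \Re(1-6iy)^{1/2}-1.$$
Each of these is at least $cy^2$ on $[0,y_0]$. ∎

## 3. Proof of Theorem 1

### 3.1 A positive recurrence

The Goulden–Jackson recurrence [GJ] states that, with $\tau(0,0)=1$,
$$\begin{aligned}(n+1)\tau(n,g)={}&4n(3n-2)(3n-4)\tau(n-2,g-1)+4(3n-1)\tau(n-1,g)\\&+4\sum_{\substack{i+j=n-2\\ g_1+g_2=g}}(3i+2)(3j+2)\tau(i,g_1)\tau(j,g_2)+2\cdot\mathbf 1_{n=g=1}.\end{aligned}$$
Let $\tau_g=\sum_n\tau(n,g)x^n$, and write $\tau_g=(1+3u)P_g(u)$ for $g\ge1$. Put
$$\vartheta=u\partial_u,\qquad B_j=3(1+u)\vartheta+j(2+3u),\qquad\mathcal L=\tfrac14(\vartheta+1)^{-1}\vartheta\,u^2(1+u)B_2B_1 .$$

**Lemma 4.** *We have $P_1=u/4$. For $g\ge2$,*
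$$P_g=\mathcal LP_{g-1}+N_g,\qquad N_g=\tfrac14(\vartheta+1)^{-1}u^2\sum_{i=1}^{g-1}(B_1P_i)(B_1P_{g-i}).\tag{5}$$
*Hence $P_g$ is a polynomial with nonnegative coefficients and exponents in $[2g-1,5g-4]$.*

*Proof.* Set $Y=1+2x(3D+2)\tau_0$. In genus zero the recurrence says $(D+1)\tau_0=Y^2$, so $DY=2x(3D+2)Y^2$. The unique power series solution with $Y(0)=1$ is $R$.

For $g\ge1$, the terms containing $\tau_g$ therefore combine into
$$\big(D+1-4xR(3D+2)\big)\tau_g=(1+u)(1+3u)(\vartheta+1)P_g.$$
The remaining terms are
$$D\big[4x^2(3D+4)(3D+2)\tau_{g-1}\big]+4x^2\sum_{i=1}^{g-1}(3D+2)\tau_i\cdot(3D+2)\tau_{g-i}+2x\mathbf 1_{g=1}.$$
For $g=1$ the square bracket equals $u/2-2x$, which gives $P_1=u/4$. For $g\ge2$, substitute
$$(3D+2)\tau_i=(1+3u)^2B_1P_i,\qquad(3D+4)(3D+2)\tau_i=(1+3u)^3B_2B_1P_i.\qquad∎$$

### 3.2 Comparison with a solvable operator

Define
$$\mathcal L_0=(1+u)^{-1/4}\frac{d^2}{dA^2}(1+u)^{1/4}.$$

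**Proposition 5.** *For all large $h$ and all $g\ge h$, as polynomials in $u$,*
$$(1-C/h)\,\mathcal L_0^{g-h}P_h\preceq P_g\preceq(1+C/h)\,\mathcal L_0^{g-h}P_h.$$

*Proof.* Put $w=\frac94u^2(1+u)^3$ and $a_g=(2g-2)(2g-3)$. From $B_ju^k=(3k+2j)u^k+3(k+j)u^{k+1}$ we get
$$k(k+1)\,wu^k\preceq\mathcal Lu^k\preceq(k+1)(k+3)\,wu^k.$$
The exponents of $P_{g-1}$ lie in $[2g-3,5g-9]$, so
$$a_gwP_{g-1}\preceq\mathcal LP_{g-1}\preceq\tfrac{25}4a_gwP_{g-1}.\tag{6}$$

We show by induction that $P_g\preceq8a_gwP_{g-1}$. Let $i+j=g$ with $i=r+1\le j$. The induction hypothesis and the lower bound in (6) give
$$P_i\preceq\tfrac u4\,8^r(2r)!\,w^r,\qquad w^rP_j\preceq\frac{(2j-2)!}{(2g-4)!}P_{g-1}.$$
We also use three simple facts:

- $B_1P_i\preceq3(5i-3)(1+u)P_i$;
- the operator $(\vartheta+1)^{-1}$ in $N_g$ contributes a factor at most $1/(2g+1)$;
- $\binom{2g-4}{2r}\ge\binom{4r}{2r}\ge16^r/(4r+1)$.

Together these give
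$$N_g\preceq b_g\,wP_{g-1},\qquad b_g=\frac54\sum_{0\le r\le g/2-1}\frac{(5r+2)(4r+1)}{2^r}.$$
The first summand is $2$, and all are at most $28$. So $b_g\le\frac52+\frac{35}2(g-2)\le\frac74a_g$, which closes the induction. Since the series converges, we have also proved that $N_g\preceq CwP_{g-1}$.

Next put $v=u/(1+u)$. By (3),
$$\mathcal L_0u^k=wu^k\Big[(k+1+\tfrac74v)(k+\tfrac14v)+\tfrac14v(1-v)\Big]\succeq k^2wu^k.$$
Expanding in $k$ shows that both $\mathcal Lu^k$ and $\mathcal L_0u^k$ have the form
$$wu^k\big(k^2+k(1+2v)\big)+u^{k+2}\cdot(\text{a cubic polynomial with bounded coefficients}).$$
Consequently
$$(1-Cg^{-2})\mathcal L_0P_{g-1}\preceq P_g\preceq(1+Cg^{-2})\mathcal L_0P_{g-1}.$$
The operator $\mathcal L_0$ preserves $\preceq$, so we may iterate. ∎

**Lemma 6.** *Fix $k\ge3$ and let $\beta=\frac25(k+\frac14)$. All roots of the polynomial $\mathcal L_0^mu^k$ lie in $[-1,0]$. If $m\to\infty$ and $A/m\to0$, then*
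$$\mathcal L_0^mu^k\sim\Big(\frac4{15}\Big)^{\beta}\frac{\Gamma(2m+\beta)}{\Gamma(\beta)}(1+u)^{-1/4}A^{-2m-\beta}.$$

*Proof.* Let $f=u^k(1+u)^{1/4}$. By (3), $d^jf/dA^j$ equals $u^{k+j}(1+u)^{1/4+j/2}$ times a polynomial of degree $j$. By Rolle's theorem and induction, this polynomial has $j$ roots in $(-1,0)$.

For the asymptotics, we first continue $f$ analytically as a function of $A$. Suppose $\arg u=\phi\in[0,\pi/2]$. The integrand in (3) has argument in $[-3\phi/2,0]$. Hence $|A(u)|\asymp A(|u|)$ and $\arg A\in[-5\phi/2,-\phi]$. The case $\phi<0$ is symmetric.

Thus $\log A$, as a function on $\Re u>0$, is a proper local homeomorphism over the strip $|\Im\log A|<\pi/2$. It is therefore a covering of that strip, and the real inverse function extends. So $f$ extends to an analytic function $f(a)$ on $\Re a>0$. It satisfies $|f(a)|\le C|a|^{-\beta}$, and $f(a)\sim(15a/4)^{-\beta}$ as $a\to0$.

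Cauchy's formula on the line $\Re a=A/j$ gives, with $\zeta=1+iy$,
$$(-1)^jf^{(j)}(A)=\frac{(j-1)!}{2\pi A^j}\int_{\mathbb R}\frac{f(A\zeta/j)}{(1-\zeta/j)^{j+1}}\,dy.$$
Take $j=2m$. Since $\beta>1$, dominated convergence applies. We conclude using $\frac1{2\pi}\int\zeta^{-\beta}e^\zeta dy=1/\Gamma(\beta)$. ∎

Let $p_g=[u^{5g-4}]P_g$, and define $\alpha_g$ by $3(5g-3)p_g=-\frac23\,108^g\alpha_g$. Taking top coefficients in (5) gives
$$\alpha_1=-\frac1{48},\qquad\alpha_g=\frac{25(g-1)^2-1}{48}\alpha_{g-1}-\frac12\sum_{i=1}^{g-1}\alpha_i\alpha_{g-i}.$$
This is the recurrence for the formal solution of Painlevé I. It is known [K, GIKM] that
$$\alpha_g\sim-\frac{3^{1/4}}{2\pi^{3/2}}\Big(\frac{8\sqrt3}5\Big)^{1/2-2g}\Gamma(2g-\tfrac12).$$
Hence $p_g\sim2^{-1/2}\pi^{-3/2}(15/4)^{2g-3/2}\Gamma(2g-\frac32)$.

Apply Lemma 6 to the monomials of $P_h$, with $h$ fixed. Since $A/g\to0$, the top monomial dominates, and it has $\beta=2h-\frac32$. Letting $h\to\infty$ in Proposition 5, we obtain
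$$P_g(u)\sim\frac{\Gamma(2g-\frac32)}{\sqrt2\,\pi^{3/2}(1+u)^{1/4}A^{2g-3/2}}\qquad(g\to\infty,\ A/g\to0).\tag{7}$$

### 3.3 A local limit theorem

**Proposition 7.** *Let $g\to\infty$, and let $x$ vary so that $A/g\to0$. Put $\sigma^2=2gD\mu$. Then, uniformly in $m$,*
$$\sigma\,\frac{\tau(m,g)x^m}{\tau_g(x)}=\frac1{\sqrt{2\pi}}e^{-(m-2g\mu)^2/2\sigma^2}+o(1).$$

*Proof.* Since $u$ has nonnegative coefficients, Proposition 5 also holds coefficientwise in $x$. So it suffices to prove the statement with $\tau_g$ replaced by $G=(1+3u)\mathcal L_0^{g-h}u^k$, for fixed $h$ and $k\ge3$.

By Section 2, $(1+u)^2/\sigma\to0$. Lemma 6, (4) and Taylor's formula give, for fixed real $s$,
$$\frac{G(xe^{s/\sigma})}{G(x)}=\exp\Big(\frac{2g\mu s}{\sigma}+\frac{s^2}2+o(1)\Big).$$
So the law with characteristic function $\varphi_G$ is asymptotically normal, with variance $\sim\sigma^2$. By Fourier inversion, it remains to dominate $|\varphi_G(s/\sigma)|$ on $|s|\le\pi\sigma$ by a fixed integrable function.

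Suppose $u\ge1$. Then $\sigma\kappa^4\asymp\sqrt g$, and $G/u^g$ has nonnegative coefficients. Lemma 3 gives the bound $(1+cs^2/g)^{-g/4}\le(1+cs^2/4)^{-1}$.

Suppose $u\le1$. By Lemma 6, $G$ is a constant times a product of factors $u+r$ with $r\ge0$. Each factor corresponds to a random variable that is $0$ with some probability $1-p$, and otherwise has characteristic function $\varphi_u$. Its masses $\pi_0,\pi_1,\pi_2$ at $0,1,2$ satisfy
$$\pi_0\pi_1+\pi_1\pi_2\ge c\big(p(1-p)+p^2u\big),$$
while its variance is at most $C(p(1-p)+p^2u)$. We also have $1-|\varphi_{u+r}(s)|^2\ge2(1-\cos s)(\pi_0\pi_1+\pi_1\pi_2)$. Multiplying over the factors gives $|\varphi_G(s/\sigma)|\le e^{-cs^2}$. ∎

*Proof of Theorem 1(i).* Choose $x$ by (1). If $A/g\not\to0$, then $gu$ is bounded along a subsequence. There $n-2g\sim3gu\log(1/u)=O(\log n)$, contrary to the hypothesis. So (7) and Proposition 7 with $m=n$ apply, and they give the formula. ∎

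### 3.4 Proof of Theorem 1(ii)

Let $m=6n$. The vertices of an unconditioned gluing are the cycles of $\rho=\rho_3\rho_2$, where $\rho_3,\rho_2\in S_m$ are uniform of cycle types $3^{2n}$ and $2^{3n}$. The permutation $\rho$ lies in a fixed coset of the alternating group. By [H], a uniform element of this coset has $V=O(\log n)$ cycles, for $V$ of the right parity, with probability
$$\sim\frac{2(\log m)^{V-1}}{m\,(V-1)!\,\Gamma(1+V/\log m)}\ \ge\ n^{-C}.\tag{8}$$

The density of the law of $\rho$ on the coset is
$$\frac12\sum_\lambda\frac{\psi^\lambda(\rho_3)\psi^\lambda(\rho_2)}{f^\lambda}\,\psi^\lambda(\rho),$$
where $\psi^\lambda$ is the irreducible character of dimension $f^\lambda$. Conjugate partitions contribute equally, and the trivial and sign characters together contribute $1$.

We use two known bounds, as in [Ga] and [P, §5]. By Fomin–Lulov [FL], $|\psi^\lambda(\rho_3)\psi^\lambda(\rho_2)|\le Cm(f^\lambda)^{5/6}$. By [Ga, Proposition 4.2], for fixed $j$ the sum of $(f^\lambda)^{-1/3}$ over $\lambda_1,\lambda_1'\le m-j$ is $O(m^{-j/3})$. So these partitions contribute a function of $L^2$ norm $O(m^{1-j/6})$. For large $j$ this is negligible compared with (8).

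If $\lambda_1=m-i$ with $1\le i<j$, then $f^\lambda\asymp m^i$. Moreover $\psi^\lambda$ is a polynomial in the numbers of $r$-cycles, of weighted degree at most $i$ when the $r$-th variable has weight $r$. On permutations with $V$ cycles, such a term is therefore $O(m^{i/3+i/2-i}V^i)=o(1)$. Thus (8) holds for $\rho$.

It remains to discard disconnected gluings. Put
$$z_n=\frac{(6n-1)!!}{9^n(2n)!}\sim\frac{6^n(n-1)!}{2\pi}.$$
For $i\le n/2$, the expected number of sets of $2i$ triangles glued only among themselves is $z_iz_{n-i}/z_n=O(1/\binom ni)$. The terms $i\ge j$ sum to $O(n^{-j})$, which is negligible. For $i<j$, the other triangles must produce between $V-6i$ and $V-1$ vertices. This has probability at most a constant times (8), so these terms are negligible too.

Finally, $\tau(n,g)$ equals $6nz_n$ times the probability of a connected gluing with $V$ vertices. ∎

## 4. Randomizing the size slightly

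From now on we work under the hypotheses of Theorem 2. The symbols $\kappa,A,\mu,\sigma$ denote the numbers determined by (1). The symbols $x,u,R,q$ denote formal series, and $f^\circ$ is the value of a series $f$ at the point (1). Then $\kappa$ is bounded, and
$$u^\circ\asymp\kappa^{-2},\qquad A\asymp\kappa^5,\qquad n\asymp g\kappa^{-4},\qquad\sigma\asymp n/\sqrt g\ge\sqrt n .$$
Let $t=\sqrt x$ be the weight per triangle. Since $q=t+O(t^3)$, power series in $t$ are also power series in $q$. Put
$$\eta=\tfrac12\sqrt{u(1+u)}=\frac{q(1+q^2)}{(1-q^2)^2},\qquad\Phi_\chi=\Gamma(\chi-\tfrac12)A^{-\chi}.$$

Our combinatorial inequalities will hold only after multiplication by a power of $R$. To absorb this power, let $J=\lceil g^{1/5}/\kappa\rceil$ and define
$$\Lambda f=\frac{(x^\circ)^n}{(R^\circ)^J}\,[t^{2n}]\,R^Jf .$$
Extend $\Lambda$ to Laurent series in $q$ by setting $\Lambda q^d=0$ for $d<0$. It has two positivity properties.

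- **(P1)** $\Lambda f\ge0$ if $f$ has nonnegative coefficients in $q$.
- **(P2)** $\Lambda f\ge0$ if $R^jf$ is a power series with nonnegative coefficients in $t$, for some integer $0\le j\le J$.

For a series in $x$, $\Lambda f$ is the expectation of $(x^\circ)^m[x^m]f$ at $m=n-\xi$, where $\xi$ has characteristic function $\varphi_R^J$. Since $R$ has a square-root singularity, each of the $J$ summands of $\xi$ has tail $O(r^{-1/2})$. Hence $\mathbb P(\xi>r)\le CJr^{-1/2}$. As $J^2=o(\sqrt n)$, we get $\xi=o(\sqrt n)$ in probability.

Let $F_g=\sum_m\tau(m,g)x^m/(6m)$. It counts unrooted triangulations with weight $1/|\mathrm{Aut}|$. Put $Z=\Lambda F_g$. Let $\tilde{\mathbb P}$ be the probability measure that gives a genus $g$ triangulation with $2m$ faces the mass $\Lambda(x^m)/(Z|\mathrm{Aut}|)$.

**Lemma 8.** *We have*
$$Z\sim\frac{\tau_g^\circ}{6n\sigma\sqrt{2\pi}}\asymp\frac{\Phi_{2g-2}}{\sigma}.$$
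*The total variation distance between the law of the length spectrum under $\tilde{\mathbb P}$ and that of $\mathbf M_{n,g}$ tends to zero.*

*Proof.* By Proposition 7, $(x^\circ)^m[x^m]F_g\sim\tau_g^\circ/(6n\sigma\sqrt{2\pi})$ when $m=n-o(\sqrt n)$.

We claim that this quantity is $O(\tau_g^\circ/(n\sigma))$ for every $m$. The series $\tau_g$ is a positive combination of powers $u^{j+2}$ with $j\ge g$. From $3ju^{j+2}\preceq Du^j$ and Lemma 3,
$$\frac{(x^\circ)^m}{m}[x^m]u^{j+2}\le\frac{(x^\circ)^m}{3j}[x^m]u^j\le\frac{C(u^\circ)^j}{g\sigma}\le\frac{C(u^\circ)^{j+2}}{n\sigma}.$$
This proves the claim. Bounded convergence and (7) now give the estimate for $Z$. They also show that $m=n-o(\sqrt n)$ in $\tilde{\mathbb P}$-probability.

It remains to compare $\mathbf M_{n-j,g}$ with $\mathbf M_{n,g}$ for $j=o(\sqrt n)$. Choose a uniform multiset of $j$ edges of the cubic graph dual to $\mathbf M_{n-j,g}$. Insert a two-sided face in each chosen edge, with multiplicity. In the triangulation, an insertion doubles an edge and places a vertex of degree two between the copies. This preserves the length spectrum.

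In positive genus, the two-sided faces of a cubic map are disjoint, and any $j$ of them can be removed. Let $X$ be their number. The triangulation we have constructed thus has density $(X)_j/\mathbb E(X)_j$ with respect to $\mathbf M_{n,g}$, where $(X)_j$ is the falling factorial. The same correspondence and Proposition 7 give, uniformly for $j=o(\sqrt n)$,
$$\mathbb E(X)_j=(3n-2j-1)_j\,\frac{[x^{n-j}]F_g}{[x^n]F_g}\sim(3nx^\circ)^j.$$
Since $(X)_j^2=\sum_i\binom ji^2i!\,(X)_{2j-i}$, the second moment of the density is at most $(1+o(1))e^{j^2/(3nx^\circ)}=1+o(1)$. So the density tends to $1$ in $L^2$. ∎

Call a series *tame* if it is a nonnegative combination of monomials $q^i\eta^ju^k$ with $|i|\le g/\kappa$, $\ j,k\ge0$ and $j+k\le6g$.

**Lemma 9.** *(a) If $f$ is tame, then $\Lambda f\le Cf^\circ/\sigma$.*

*(b) Uniformly for $g\le j\le6g$ and even $i=O(1/\kappa)$,*
$$\Lambda(q^iu^j)=(q^\circ)^i\Big(\Lambda u^j+o\big((u^\circ)^j/\sigma\big)\Big).$$

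*Proof.* For odd $d$, $\Lambda q^d=0$. For even $d\ge0$, the number $\Lambda q^d/(q^\circ)^d$ is the $n$-th Fourier coefficient of $\varphi_R^J\varphi_{q^2}^{d/2}$. Integrate by parts once. By Lemma 3,
$$\int|(\varphi_R^J)'|\le C\big(1+\sqrt{\kappa^2J}\big),\qquad\int|(\varphi_{q^2}^{d/2})'|\le C\big(1+\sqrt{\kappa d}\big).$$
Therefore
$$\Lambda q^d\le C(q^\circ)^d\,\frac{\sqrt{g+\kappa d}}n.\tag{9}$$

Under the weights $(q^\circ)^d[q^d]$, the exponent $d$ has mean $O(1/\kappa)$ in both $u$ and $\eta$. So (a) follows from (9) and Jensen's inequality.

In $u^j$, the variable $d/2-j$ is a sum of $2j$ independent geometric variables with ratio $e^{-2\kappa}$. Its law is unimodal, with maximum $O(\kappa/\sqrt g)$. Shifting $d$ by $i$ thus changes its law by $O(g^{-1/2})$ in total variation. By (9) and Cauchy–Schwarz, the error in (b) is $O(g^{-1/4}(u^\circ)^j/\sigma)$. ∎

## 5. Counting triangulations with tight boundaries

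Consider maps of genus $h$ with $b$ labelled faces, called *holes*, in which all other faces are triangles. Each hole is punctured and has a marked corner. A hole is *tight* if its contour is a shortest path in its homotopy class. We say *tight map* when all the holes are tight. Write $\chi=2h-2+b$ for minus the Euler characteristic.

Let $T_h(\ell_1,\dots,\ell_b)$ count tight maps with these hole degrees, with weight $t$ per triangle. Put
$$\hat T_h(\ell_1,\dots,\ell_b)=R^{-\sum\ell_i/2}\,T_h(\ell_1,\dots,\ell_b).$$
Let $W_h(y_1,\dots,y_b)$ count all maps, tight or not, with weight $y_i^{-\ell-1}$ when the $i$-th hole has degree $\ell$. Put $y(z)=S+\sqrt R(z+1/z)$, where $2tS=1-1/R$. We use two results of [BGM, §§2.2–2.3].

- If $\chi\ge1$, then
$$\omega_h(z_1,\dots,z_b):=W_h\big(y(z_1),\dots,y(z_b)\big)\prod_i y'(z_i)=\sum\hat T_h(\ell_1,\dots,\ell_b)\prod_i z_i^{-\ell_i-1}.$$
- Tight annuli with two holes of degree $\ell$, only the first having a marked corner, have generating function $R^\ell$.

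Let $H(r)=r/2$ for positive even $r$, and $H(r)=0$ otherwise. Put
$$K(\ell,m,a)=m\big[H(\ell+m-a)+H(\ell-m-a)-H(m-\ell-a)\big].$$
Then $0\le K\le m\ell$, and $K=0$ for $a\ge\ell+m$. Finally, let
$$U_\ell=q^{1-\ell}+q^{3-\ell}+\dots+q^{\ell-1},\qquad U_\ell^\circ=\frac{\sinh\kappa\ell}{\sinh\kappa}\le\ell e^{\kappa\ell}.$$

**Lemma 10.** *Let $I$ be a list of hole degrees, and set $\hat T_h(0,I)=0$. If $\chi\ge2$, then*
$$\hat T_h(\ell,I)-\frac{\hat T_h(\ell+1,I)+\hat T_h(\ell-1,I)}{U_2}=s_\ell(I),\tag{10}$$
*where*
$$\begin{aligned}s_\ell(I)={}&\sum_{a,a'\ge1}H(\ell-a-a')\Big[\hat T_{h-1}(a,a',I)+\sum\hat T_{h_1}(a,I_1)\hat T_{h_2}(a',I_2)\Big]\\&+\sum_{m\in I}\sum_{a\ge1}K(\ell,m,a)\,\hat T_h(a,I\setminus m).\end{aligned}$$
*The inner sum is over $h_1+h_2=h$ and $I_1\sqcup I_2=I$ such that both factors have $\chi\ge1$. If $\chi=1$, then (10) holds with nonnegative constants $s_\ell(I)$.*

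At $t=0$ this is a form of Norbury's recursion [N].

*Proof.* Tutte's equation [E, Chapters 1 and 3] reads
$$\begin{aligned}\big(y-ty^2-2W_0(y)\big)W_h(y,y_I)={}&W_{h-1}(y,y,y_I)+{\sum}'W_{h_1}(y,y_{I_1})W_{h_2}(y,y_{I_2})\\&+\sum_j\partial_{y_j}\frac{W_h(y,y_{I\setminus j})-W_h(y_I)}{y-y_j}+Q(y_I).\end{aligned}$$
Here the primed sum omits the terms containing the disc function $W_0(y)$, and $Q$ does not depend on $y$. The classical disc and cylinder formulas [E, Chapter 3] are
$$y-ty^2-2W_0(y)=\frac{z\,y'(z)}R\Big(1-\frac{z+1/z}{U_2}\Big),\qquad W_0(y,y_j)\,y'(z)y'(z_j)=\frac1{(zz_j-1)^2}.$$

Multiply Tutte's equation by $R\prod_jy'(z_j)$, and extract the coefficient of $z^{-\ell}$ for $\ell\ge1$. The left side gives the left side of (10), and $Q$ disappears. Since $(z-1/z)^{-2}=\sum_rH(r)z^{-r}$, the term $W_{h-1}$ and the products without a cylinder factor give the first line of $s_\ell$.

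Group the two terms containing $W_0(y,y_j)$ with the $j$-th derivative term. They send a monomial $z^{-a-1}$ of $\omega_h(z,z_{I\setminus j})$ to
$$\frac{z^{1-a}}{(z-1/z)^2}\Big[\frac1{(z-z_j)^2}+\frac1{(zz_j-1)^2}\Big]-\partial_{z_j}\frac{z_j^{-a}}{(z_j-1/z_j)(z+1/z-z_j-1/z_j)}.$$
In the expansion for $|z|>|z_j|>1$, the coefficient of $z^{-\ell}z_j^{-m-1}$ is $K(\ell,m,a)$.

If $\chi=1$, the right side involves only the cylinder function, so $s_\ell$ does not depend on $t$. Setting $t=0$ in (10) shows that it counts maps, and hence is nonnegative. ∎

Equation (10) has a unique solution in power series, because $1/U_2=O(q)$. That solution is
$$\hat T_h(\ell,I)=U_2\sum_{j\ge1}q^{\max(j,\ell)}U_{\min(j,\ell)}\,s_j(I).$$
By induction on $\chi$, all the $\hat T_h$ and $s_j$ have nonnegative coefficients in $q$. Solving (10) forward from $\ell=1$ gives instead
$$\hat T_h(\ell,I)=U_\ell\,\hat T_h(1,I)-U_2\sum_{j<\ell}U_{\ell-j}\,s_j(I).\tag{11}$$
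Put $E_{h,b}=\hat T_h(1,\dots,1)$. Applying (11) to each hole in turn, we obtain, coefficientwise in $q$,
$$0\preceq\hat T_h(\ell_1,\dots,\ell_b)\preceq E_{h,b}\prod_iU_{\ell_i}.\tag{12}$$

**Lemma 11.** *For $\chi\ge1$, $E_{h,b}$ is a polynomial in $\eta,u$ with nonnegative coefficients and degree at most $3\chi$. Uniformly in $h$ and $b$,*
$$E_{h,b}^\circ\le(C\kappa)^b\,\Phi_\chi .$$
*For fixed $k\ge1$, we have $\Lambda E_{g-k,2k}\sim(4\sinh^2\kappa)^kZ$.*

*Proof.* A hole of degree one is automatically tight, and it is a leaf of the dual graph. Deleting this leaf and smoothing its neighbour leaves a marked side of an edge. Therefore
$$T_h(1)=t\tau_h\quad(h\ge1),\qquad T_h(1^{b+1})=t(6D+b)T_h(1^b).\tag{13}$$
Using $DR=uR$, $\ tR^{-1/2}(1+3u)=\eta$ and $T_0(1,1)=R$, this becomes
$$E_{h,1}=\eta P_h,\qquad E_{0,3}=2\eta,\qquad E_{h,b+1}=\eta\big(6u(1+u)\partial_u+b\big)E_{h,b}.$$
The last operator multiplies $\eta^iu^j$ by $\eta\big(6j(1+u)+3i(1+2u)+b\big)$. This proves the first claim. It also gives $E_{h,b+1}^\circ\le C\chi\kappa A^{-1}E^\circ_{h,b}$.

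The bound on $E_{0,3}^\circ$ is immediate. The bound on $E_{h,1}^\circ$ follows from (7) for large $h$, and from $\deg P_h=5h-4$ for the remaining $h$. The general bound follows by induction on $b$.

By (13), the coefficient of $x^m$ in $T_{g-k}(1^{2k})$ is $(6m+O(1))^{2k-1}\tau(m-k,g-k)$. The factor $R^{-k}$ in $E_{g-k,2k}$ replaces $J$ by $J-k$. Proposition 7 and bounded convergence give
$$\Lambda E_{g-k,2k}\sim\Big(\frac{x^\circ}{R^\circ}\Big)^k\frac{(6n)^{2k-1}\tau_{g-k}^\circ}{\sigma\sqrt{2\pi}}.$$
By (7), $\tau_{g-k}^\circ/\tau_g^\circ\sim(A/2g)^{2k}$. So the ratio to $Z$ is asymptotic to $(36\mu^2A^2x^\circ/R^\circ)^k=(4/u^\circ)^k$. ∎

We will also use the elementary bound
$$\sum_{\substack{\chi_1+\chi_2=\chi\\ \chi_1,\chi_2\ge1}}\Phi_{\chi_1}\Phi_{\chi_2}\le C\,\frac{\Phi_\chi}{\chi}.\tag{14}$$

Fix $k$ and $L$. For $\ell_1,\dots,\ell_k\le L/\kappa$, write $\boldsymbol\ell=(\ell_1,\ell_1,\dots,\ell_k,\ell_k)$. Constants may now depend on $k$ and $L$, and all estimates are uniform in $\boldsymbol\ell$.

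**Proposition 12.** *For $k\ge1$,* $\ \Lambda\hat T_{g-k}(\boldsymbol\ell)\sim Z\prod_{i=1}^k4\sinh^2(\kappa\ell_i)$.

*Proof.* The series $E=E_{g-k,2k}$ is a positive combination of powers $u^j$ with $g\le j\le6g$. The product $\prod U_{\ell_i}^2$ is a positive combination of even powers $q^i$ with $i=O(1/\kappa)$. By Lemmas 8, 9(b) and 11, $\Lambda(E\prod U_{\ell_i}^2)$ has the stated asymptotics.

We now bound the terms discarded in passing from (11) to (12). Let $\chi=2g-2$. In $s_j(I)$, all hole degrees are at most $2L/\kappa$, and $H\le C/\kappa$ and $K\le Cm/\kappa$. By (12), Lemma 11 and (14), $s_j(I)$ is dominated by a tame series of value at most
$$C\kappa^{-3}\,\Phi_{\chi-1}\prod_{m\in I}\kappa m .$$
Also $(U_2\sum_{j<\ell}U_{\ell-j})^\circ\le C\kappa^{-2}\cdot\kappa\ell$, and $\kappa^{-5}\Phi_{\chi-1}\asymp\Phi_\chi/g$.

Hence $E\prod U_{\ell_i}^2-\hat T_{g-k}(\boldsymbol\ell)$ is nonnegative and dominated by a tame series of value $O\big(g^{-1}\Phi_\chi\prod(\kappa\ell_i)^2\big)$. By (P1) and Lemmas 8 and 9(a), its image under $\Lambda$ is $O\big(g^{-1}Z\prod(\kappa\ell_i)^2\big)$. ∎

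## 6. Cutting along shortest curves

### 6.1 Curves in the dual picture

Take the dual graph of a map, and remove a small disc around the vertex dual to each hole. This gives a compact surface $\Sigma$ with an embedded graph $G$. The vertices of $G$ are trivalent and have weight $t$. A hole of degree $\ell$ becomes a boundary circle on which $\ell$ edge-ends terminate. The *regions*, that is, the components of $\Sigma\setminus G$, are discs. Conversely, every such pair $(\Sigma,G)$ in which each boundary circle meets $G$ comes from a map.

The length of a curve transverse to $G$ is its number of crossings with $G$. This gives each homotopy class the same length as before.

A *multicurve* is a nonempty family of disjoint, pairwise non-isotopic simple closed curves, none contractible or boundary-parallel. It is *taut* if each component is shortest in its class.

Every multicurve has a taut representative, and every simple class has a simple shortest representative. Indeed, take shortest curves in general position with the fewest double points. If a double point remains, there is an embedded monogon or bigon [HS]. Deleting the monogon, or exchanging the sides of the bigon, reduces the number of double points without increasing total length.

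Cutting a closed or tight map along a taut multicurve produces tight maps, because each region is cut along disjoint arcs.

Let $\mathrm{sep}$ denote the least total length of a multicurve that disconnects the surface. A simple arc with ends on the boundary is *essential* if it does not cut off a disc. We record four facts.

**(T0)** *If an arc and a subarc $\beta$ of a shortest curve bound a disc, then the arc is at least as long as $\beta$.*

Otherwise the curve could be shortened. In particular, in a tight map, an edge with both ends on the boundary is an essential arc. If it were not, a parallel copy of length zero would violate (T0).

**(T1)** *Let $\Sigma_0\subset\Sigma$ be a connected subsurface with noncontractible boundary curves and $0<\chi(\Sigma_0)<\chi(\Sigma)$. Then $\mathrm{sep}$ is at most the length of $\partial\Sigma_0\setminus\partial\Sigma$.*

To see this, add to $\Sigma_0$ all annular components of its complement. The remaining frontier is a disconnecting multicurve.

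**(T2)** *Let $\chi(\Sigma)\ge2$, and let $\alpha$ be an essential simple arc. Suppose the one or two boundary circles it meets have total length $p$. A regular neighbourhood of $\alpha$ and these circles is a pair of pants with noncontractible boundary curves. Its frontier has length at most $p+2|\alpha|$ if $\alpha$ is transverse to $G$, and length $p-2$ if $\alpha$ is an edge of $G$.*

The frontier follows the circles once and the arc twice. A contractible frontier curve would make $\alpha$ inessential or $\Sigma$ an annulus.

**(T3)** *On a closed surface of genus at least two, a connected union of closed curves of total length less than $\mathrm{sep}/2$ lies in an embedded disc or annulus.*

Suppose the union has noncyclic image in $\pi_1(\Sigma)$. Then two of the generators given by a spanning tree do not commute, so they generate a free group of rank two. A regular neighbourhood of the corresponding subgraph is $\pi_1$-injective and has $\chi=1$. Its boundary is shorter than $\mathrm{sep}$, contradicting (T1). So the image is cyclic. Filling the contractible boundary circles of a regular neighbourhood of the union then gives a disc or an annulus.

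### 6.2 Collars

Let $Y$ be a tight map with $\chi\ge1$, and let $B$ be a set of its boundary circles. A *collar* is a union of disjoint annuli, one for each circle in $B$, each bounded by that circle and by a curve of the same length.

Call $Y$ *lean* if no collar contains a vertex of $G$. Call it *clean* if, in addition, no edge has both ends on $B$.

For each tight annulus with a marked corner on its first boundary, fix a corner on its second boundary. Using these corners, we can glue one annulus by its second boundary to each circle in $B$. Call this operation $\Psi$. The choices of annuli have generating function $R^{p}$, where $p$ is the total length of $B$.

**Lemma 13.** *The operation $\Psi$ maps the pairs (lean map, annuli) onto the tight maps with the same genus and hole degrees. It is injective on the pairs whose first member is clean.*

*Proof.* By (T0), no region of a tight annulus meets the same boundary circle in two segments. So the regions remain discs after gluing. Also by (T0), a simple curve can be pushed out of the annuli without becoming longer. So all holes remain tight.

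For surjectivity, cut off a collar containing as many vertices as possible.

For injectivity, let $\mathcal C$ be a collar with lean complement $Y$, and let $\mathcal C'$ be any other collar. Write $\partial\mathcal C$ and $\partial\mathcal C'$ for their frontiers. Each arc of $\partial\mathcal C'$ inside $\mathcal C$ cuts off a bigon contained in $\mathcal C$. Push $\partial\mathcal C'$ across these bigons, innermost first. By (T0), $\mathcal C'$ remains a collar, and it still contains the same vertices of $Y$.

At the end the two frontiers are disjoint. So $\mathcal C'\cap Y$ lies in a collar of $Y$, and contains no vertex. It follows that any two collars with lean complements contain the same vertices.

Suppose now that $Y$ is clean. No edge crosses $\partial\mathcal C$ twice: the segment between consecutive crossings can lie neither in $Y$ nor in a tight annulus. So the vertex set of $\mathcal C$ determines which parts of $G$ lie in $\mathcal C$.

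Finally, each region of an annulus meets $\partial\mathcal C$ at most once. So, in each region of the glued map, every arc of $\partial\mathcal C$ joins the two ends of a maximal boundary interval lying in $\mathcal C$. This determines $\mathcal C$, and hence the pair. ∎

### 6.3 There are no short separating multicurves

Put $L_*=\sqrt{\log g}/\kappa$. Let $\mathcal X$ be the generating function of those maps counted by $T_{g-k}(\boldsymbol\ell)$ that have $\mathrm{sep}\le3L_*$. For $k=0$, use closed triangulations weighted by $1/|\mathrm{Aut}|$.

**Proposition 14.** *For $k\ge0$,* $\ \Lambda\big(R^{-\sum\ell_i}\mathcal X\big)=o\big(Z\prod_i(\kappa\ell_i)^2\big)$.

*Proof.* In each such map, choose a shortest disconnecting multicurve, with component lengths $a_1,\dots,a_r$. By minimality it splits the surface into exactly two pieces $Y_1,Y_2$, and each component borders both. Number the pieces so that $\chi_1\ge\chi_2\ge1$. We have $\chi_1+\chi_2=2g-2$.

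Among the taut representatives, choose one that minimizes the number of vertices in $Y_1$. Then $Y_1$ is lean with respect to its $r$ new holes.

It is also clean. Otherwise, remove from $Y_1$ the pair of pants that (T2) associates with an offending edge. Since $\chi_1\ge2$, some remaining component has $\chi\ge1$. Its frontier has length at most $\sum a_i-2$, which contradicts (T1).

Define the *type* of the splitting to consist of $r$, the $a_i$, $\chi_1$, and the distribution of the old holes between the pieces. There are $\prod a_i$ ways to mark the new holes compatibly, and the marked pieces determine the original map. Apply Lemma 13 to $Y_1$. We find that the contribution $\mathcal X'$ of one type satisfies, coefficientwise in $t$,
$$\Big(\prod a_i\Big)R^{\sum a_i}\mathcal X'\preceq T_{h_1}(\mathbf a,I_1)\,T_{h_2}(\mathbf a,I_2).$$

For large $g$ we have $\sum a_i+\sum\ell_i\le J$. Use (P2), and then (P1), (12), Lemma 11 and Lemma 9(a). This gives
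$$\Lambda\big(R^{-\sum\ell_i}\mathcal X'\big)\le\frac{\Lambda(\hat T_{h_1}\hat T_{h_2})}{\prod a_i}\le\frac C\sigma\,\Phi_{\chi_1}\Phi_{\chi_2}\prod_{i=1}^k(\kappa\ell_i)^2\prod_{i=1}^r\big(C^2\kappa^2a_ie^{2\kappa a_i}\big).$$
Since $\sum_aae^{-sa}\le s^{-2}$, the sum of the last product over all $r$ and all $\mathbf a$ with $\sum a_i\le3L_*$ is at most
$$e^{3(2+2C)\kappa L_*}\sum_{r\ge1}\Big(C^2\kappa^2\sum_{a\ge1}ae^{-2C\kappa a}\Big)^r\le e^{O(\sqrt{\log g})}.$$
By (14) and Lemma 8, the sum over all types is at most $g^{-1}e^{O(\sqrt{\log g})}Z\prod(\kappa\ell_i)^2$. ∎

## 7. Proof of Theorem 2

Let $\mathcal E$ be the set of closed genus $g$ triangulations with $\mathrm{sep}>L_*$. Proposition 14 with $k=0$ gives $\tilde{\mathbb P}(\mathcal E)\to1$.

Let $N(M)$ be the number of ordered $k$-tuples of distinct primitive unoriented classes in $M$ with lengths $\ell_1,\dots,\ell_k$. Let $\mathcal N$ be the generating function of $\mathcal E$ with weight $N(M)/|\mathrm{Aut}\,M|$. We will prove that, for large $g$ and coefficientwise in $t$,
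$$T_{g-k}(\boldsymbol\ell)-\mathcal X\ \preceq\ \mathcal N\prod_{i=1}^k\big(2\ell_iR^{\ell_i}\big)\ \preceq\ T_{g-k}(\boldsymbol\ell).\tag{15}$$

**Step 1: short classes form multicurves.** Let $M\in\mathcal E$. By (T3), a shortest curve in a primitive class of length at most $L/\kappa$ lies in an annulus, so the class is simple. Again by (T3), shortest curves in two distinct such classes are disjoint. So each tuple counted by $N(M)$ is a multicurve. It does not disconnect the surface, since $kL/\kappa<L_*$.

Orient the $k$ classes. Cutting along a taut representative gives a tight map $Y$ of genus $g-k$ with hole degrees $\boldsymbol\ell$. Let $B$ consist of the left sides of the curves. Call the representative lean if $Y$ is lean.

**Step 2: there is exactly one lean representative**, up to isotopy preserving $G$.

There are finitely many taut representatives. To each one, assign the signed number of vertices swept by a homotopy from a fixed representative, counting motion to the left positively. This number does not depend on the homotopy, because every map from a torus to $\Sigma$ has degree zero. A representative that maximizes it is lean.

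Let $\gamma,\gamma'$ be two lean representatives. Move them by isotopies preserving $G$ so that they cross as few times as possible. By Step 1, $\gamma_i$ and $\gamma'_j$ are disjoint for $i\ne j$.

Suppose $\gamma_i$ crosses $\gamma_i'$. By (T3) their union lies in an annulus. So some arc of $\gamma_i'$ cuts off an innermost bigon on the left of $\gamma_i$. By (T0) its two sides have equal length. Hence it lies in a collar and contains no vertex. Edges then run straight across it, so it can be removed by an isotopy preserving $G$. This is a contradiction.

So $\gamma_i$ and $\gamma_i'$ are disjoint, and they bound an annulus lying on the left of one of them. This annulus is part of a collar and contains no vertex. Hence the two representatives coincide.

**Step 3: the upper bound in (15).** The lean map $Y$ is clean. Otherwise (T2) and (T1) would give $\mathrm{sep}(M)\le4L/\kappa$.

Let $\mathcal Y$ be the set of maps $Y$ obtained in this way, with all choices of orientations and of a marked corner on each curve. By Step 2, its generating function is $\mathcal N\prod2\ell_i$. The injectivity in Lemma 13 gives the upper bound.

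**Step 4: the lower bound in (15).** Take a map counted by $T_{g-k}(\boldsymbol\ell)$ with $\mathrm{sep}>3L_*$. By Lemma 13, it comes from a lean map $Y$, which also has $\mathrm{sep}>3L_*$. We show that $Y\in\mathcal Y$.

By (T2) and (T1), every essential simple arc in $Y$ is longer than $L_*$. Together with (T0), this shows that no region of $Y$ meets the boundary in two segments. Glue the holes in pairs, matching the marked corners. The regions remain discs, so we obtain a closed triangulation $M$ with $k$ seams.

Any family of disjoint simple curves in $M$ of total length at most $L_*$ meets $Y$ in closed curves and inessential arcs. By (T0), it can be pushed off the seams without becoming longer. This has two consequences.

First, the seams are taut, because the holes of $Y$ are tight.

Second, $M\in\mathcal E$. Otherwise, push a disconnecting multicurve of length at most $L_*$ into $Y$, and discard its components that are parallel to seams. The rest, together with the seams, disconnects $M$. So the rest disconnects $Y$, contradicting $\mathrm{sep}(Y)>3L_*$.

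Thus $Y\in\mathcal Y$, and (15) is proved.

**Step 5: moments.** Divide (15) by $R^{\sum\ell_i}$ and apply $\Lambda$, using (P2). Propositions 12 and 14 give
$$\tilde{\mathbb E}\big[N\mathbf 1_{\mathcal E}\big]=\frac{\Lambda\mathcal N}Z\sim\prod_{i=1}^k\frac{4\sinh^2(\kappa\ell_i)}{2\ell_i}=\prod_{i=1}^k\frac{\cosh(2\kappa\ell_i)-1}{\ell_i},$$
uniformly for $\ell_1,\dots,\ell_k\le L/\kappa$.

If $\theta>0$, these converge to the joint factorial moments of the Poisson variables in (i).

If $\theta=0$, then $n=2g\mu\sim15g\kappa^{-4}$, so $2\kappa\sim(240g/n)^{1/4}\to0$. For $0\le a<b$,
$$\sum_{a\le2\kappa\ell<b}\frac{\cosh(2\kappa\ell)-1}{\ell}\longrightarrow\int_a^b\frac{\cosh s-1}s\,ds.$$
So the joint factorial moments of the counts in disjoint bounded intervals, taken on $\mathcal E$, converge to those of the Poisson process in (ii).

Since $\tilde{\mathbb P}(\mathcal E)\to1$, the method of moments proves both statements under $\tilde{\mathbb P}$. Lemma 8 transfers them to $\mathbf M_{n,g}$. ∎
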